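\documentclass[11pt,a4paper,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint,enumerate,hyperref}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathbb H}
\newcommand{\om}{\Omega}
\newcommand{\pom}{\partial\Omega}
\newcommand{\1}{\mathbf 1}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\diver}{div}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator*{\essinf}{ess\,inf}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{question}[equation]{Question}
\newtheorem{definition}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

\begin{document}
\title[The $L^p$ Dirichlet problem for all $p>1$]{The domains in which the $L^p$ Dirichlet problem is solvable for all $p>1$}
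\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We characterize the bounded corkscrew domains with Ahlfors regular boundary in which the $L^p$ Dirichlet problem for the Laplacian is solvable for \emph{every} $p>1$. The distance to the boundary must be comparable to functions that are superharmonic up to arbitrarily small Carleson errors. This answers a question of Feneuil, Li and Zhuge. In a chord-arc domain, the least possible error is comparable to $p_\om-1$, where $p_\om$ is the critical exponent.

We also characterize, by distances and areas alone, the chord-arc domains in which the $L^p$ estimate on boundary layers holds asymptotically with constant $1$ for every $p>1$. They are the asymptotically mean convex domains, a class that contains all convex, vanishing chord-arc and strongly quasiconvex domains.
\end{abstract}

\maketitle

\noindent{\bf Keywords:} $L^p$ Dirichlet problem, Poisson kernel, Carleson measures, barriers, mean convexity, chord-arc domains.

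\tableofcontents

\section{Introduction}

\subsection{Motivation and main results}
Let $\om\subset\R^n$, $n\ge2$, be a bounded corkscrew domain with Ahlfors regular boundary. Write $\delta=\dist(\cdot,\pom)$, and let $\sigma$ be the surface measure. We denote by $(D)_p$ the solvability of the $L^p$ Dirichlet problem for the Laplacian (Definition~\ref{def.Dp}), and we set
\[p_\om:=\inf\{p>1:\ (D)_p\text{ holds}\}\in[1,\infty].\]
By \cite{AHMMT}, $p_\om<\infty$ exactly when $\pom$ is uniformly rectifiable and $\om$ satisfies the weak local John condition. Feneuil, Li and Zhuge asked about the other end of the range \cite[Question 1.1]{FLZ}.

\begin{question}\label{Q}
Which domains satisfy $p_\om=1$?
\end{question}

The two basic examples owe this property to different mechanisms. In a convex domain the Poisson kernel is bounded. In a vanishing chord-arc domain it can be unbounded, but its logarithm is in VMO \cite{JKvmo,KT97}. The following index accounts for both, and for every other example. For a measurable $a\ge0$ on $\om$, put
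\[\|a\|_{\mathcal C}:=\|a\|_\infty+\sup_{x\in\pom,\,r>0}r^{1-n}\int_{B(x,r)\cap\om}a\,\frac{dX}{\delta}.\]

\begin{definition}\label{def.kappa}
An {\bf $\epsilon$-barrier} is a continuous function $D$ on $\om$ such that $D/\delta$ is bounded above and below by positive constants, and
\[\Delta D\le a\,\delta^{-2}D\quad\text{in distributions, for some $a\ge0$ with }\|a\|_{\mathcal C}\le\epsilon.\]
The {\bf concavity index} $\kappa(\om)$ is the infimum of the numbers $\epsilon$ for which an $\epsilon$-barrier exists.
\end{definition}

The bounds on $D/\delta$ may depend on $\epsilon$. For $D=\delta$, the quantity $-\Delta\delta$ is the mean curvature of the parallel surfaces, so the condition asks that its negative part be small in a Carleson norm. We call a domain \emph{mean convex} if $\delta$ is superharmonic in it. For $C^2$ domains this is the usual notion \cite{LLL}.

Our first theorem answers Question~\ref{Q}. It assumes neither rectifiability nor quantitative connectivity.

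\begin{theorem}\label{ThA}
Let $\om\subset\R^n$, $n\ge2$, be a bounded corkscrew domain with Ahlfors regular boundary. Then
\[(D)_p\text{ holds for all }p\in(1,\infty)\quad\Longleftrightarrow\quad\kappa(\om)=0.\]
If $\om$ is a chord-arc domain, then moreover
\[C^{-1}(p_\om-1)\le\kappa(\om)\le C(p_\om-1),\]
where $C$ depends only on $n$ and the chord-arc constants.
\end{theorem}

\begin{remark}\label{rm.cone}
The criterion involves the choice of a defining function, as does the Diederich--Forn\ae ss index \cite{DF}. An implicit ingredient of this kind is to be expected. Suppose $\om$ is smooth except at one point, near which it is the cone over a smooth domain $O\subset\mathbb S^{n-1}$. Then $p_\om=1$ if and only if the first Dirichlet eigenvalue of $O$ is at least $n-1$ (Appendix~\ref{S.app}). Every answer to Question~\ref{Q} must decide this inequality for every $O$.
\end{remark}

The implicit ingredient disappears when we ask for the constant of the half-space. Let $u_f$ be the harmonic extension of $f$, let $\Sigma_t:=\{X\in\om:t<\delta(X)<2t\}$, and put
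\[P_p(\om):=\limsup_{t\to0}\ \sup\Big\{\Big(\frac1t\int_{\Sigma_t}|u_f|^p\Big)^{1/p}:\ f\in C(\pom),\ \|f\|_{L^p(\sigma)}\le1\Big\}.\]
By Lemma~\ref{lem.point}, $p_\om=1$ if and only if $P_p(\om)<\infty$ for all $p>1$. In a chord-arc domain one always has $P_p(\om)\ge1$. Below, $c_n$ is the volume of the unit ball of $\R^{n-1}$.

\begin{definition}\label{def.AMC}
A bounded chord-arc domain is {\bf asymptotically mean convex} if for each $\epsilon>0$ there is $\eta>0$ with the following two properties.
\begin{itemize}
\item[(M1)] $\fint_{B(X,\rho)}\delta\le(1+\epsilon)\delta(X)$ whenever $X\in\om$ and $0<\rho<\delta(X)<\eta$.
\item[(M2)] $\sigma(B(x,r))\le(1+\epsilon)c_nr^{n-1}$ whenever $x\in\pom$, $0<r<\eta$, and $\pom\cap B(x,r/\eta)$ lies within distance $\eta r$ of a hyperplane.
\end{itemize}
\end{definition}

Thus all blow-ups are mean convex, and flat pieces of the boundary carry no excess area. Let $k^Y$ be the Poisson kernel with pole $Y$, and put
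\[b_t:=\frac1t\int_{\Sigma_t}k^Y\,dY.\]
In a half-space, $b_t\equiv1$.

\begin{theorem}\label{ThB}
For a bounded chord-arc domain $\om\subset\R^n$, $n\ge2$, the following are equivalent.
\begin{enumerate}[(i)]
\item $\om$ is asymptotically mean convex.
\item $P_p(\om)=1$ for all $p\in(1,\infty)$.
\item For every $\eta>0$, \ $\displaystyle\lim_{t\to0}\sup_{x\in\pom}t^{1-n}\sigma\big(\{b_t>1+\eta\}\cap B(x,t)\big)=0$.
\end{enumerate}
Each of them implies $(D)_p$ for all $p\in(1,\infty)$.
\end{theorem}

This is a one-sided counterpart of the Kenig--Toro characterization of vanishing chord-arc domains \cite{KT97,KT03}. Mean convex domains replace half-spaces, and an upper bound for the Poisson kernel replaces the VMO condition.

\begin{corollary}\label{Cor}
A bounded chord-arc domain is asymptotically mean convex, and so satisfies $(D)_p$ for all $p>1$, in each of the following cases:
\begin{enumerate}
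\item it is mean convex (in particular, if it is convex);
\item its unit normal is in VMO;
\item it is strongly quasiconvex in the sense of \cite[Definition 1.8]{FLZ};
\item it is locally the region above the graph of $g+h$, where $g,h$ are Lipschitz, $g$ is convex and $\nabla h\in\mathrm{VMO}$.
\end{enumerate}
\end{corollary}

Case (1) contains domains with non-convex blow-ups, such as the part of the unit ball where $|x|<|y|$, for $(x,y)\in\R^m\times\R^m$ and $m\ge2$.

\begin{remark}\label{rm.M2}
Condition (M2) cannot be dropped. For each $p\in(1,2)$ there is a planar Lipschitz domain in which $(D)_p$ fails although all blow-ups are half-planes (Appendix~\ref{S.app}).
\end{remark}

\subsection{Earlier methods and their limits}
The classical condition equivalent to $(D)_p$ is a reverse H\"older inequality for the Poisson kernel. Other equivalent conditions appear in \cite{Shen,MPT}. They are estimates for solutions, rather than conditions on the domain.

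The geometric theory of \cite{DJ,AHMMT} rests on big pieces of good subdomains, and produces some large exponent. Comparisons between the Green function and the distance, as in \cite{DM}, detect uniform rectifiability, which does not determine $p_\om$.

For the full range of exponents, the closest result is that of \cite{FLZ}. There, $(D)_p$ is shown to survive small bi-Lipschitz deformations of a Lipschitz graph domain. It follows that $p_\om=1$ for strongly quasiconvex domains, that is, for domains which at small scales are arbitrarily small bi-Lipschitz deformations of convex ones. The method was extended to the Poisson--Neumann problem in \cite{FL}. It needs a model domain and a map from it, and it yields no necessary condition. The converse in \cite{KT03} starts from a VMO condition, which convex corners violate.

\subsection{Main ideas of the proofs}
An $\epsilon$-barrier is a supersolution of $\Delta-V$, where $V=a/\delta^2$, so it bounds the Poisson kernel of that operator. This is related to Ancona's strong barriers \cite{Anc}, where the potential has the opposite sign. To return to the Laplacian we use Khasminskii's lemma \cite{Kha}, which needs a bound for the Green potential of $V$. Nothing is known about harmonic measure at that stage, and we obtain the bound from an $L\log L$ estimate that closes by absorption.

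For the converse we build a superharmonic function comparable to $\delta e^\psi$, with $|\nabla\psi|\,dX$ a small Carleson measure. The model is the Garnett--Jones theorem \cite{GJ}. We use the iteration of Rubio de Francia as in \cite{CJR}, and an extension in the spirit of Varopoulos \cite{Varo}. The operator that we iterate comes from the obstacle problem.

In Theorem~\ref{ThB}, the analysis near flat points follows the scheme of \cite{Sem,KT97,KT03}: Lipschitz approximation in one direction and a Rellich identity in the other. The main new step is to deduce mean convexity from $b_t\le1$, on a boundary where curvature has no classical meaning. We test this inequality against $|\nabla U|$, where $\Delta U=\lambda^2U$ and $U=1$ on the boundary, and we obtain $|\nabla U|\le\lambda U$. Bounds of this type are classical \emph{consequences} of mean convexity in smooth domains \cite{Sperb}. Here the bound says that $-\lambda^{-1}\log U$ is superharmonic, and this function tends to $\delta$ as in Varadhan's formula \cite{Vara}.

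\section{Preliminaries}

\subsection{Notation and definitions}
Ahlfors regularity means that $\sigma=\mathcal H^{n-1}|_{\pom}$ satisfies $\sigma(B(x,r))\approx r^{n-1}$ for $x\in\pom$ and $r<\diam\pom$. The corkscrew condition means that each such $B(x,r)\cap\om$ contains a ball of radius $cr$. A chord-arc domain has, in addition, exterior corkscrews and Harnack chains.

In Sections 2 and 3, $\om$ is as in Theorem~\ref{ThA}. Unless we say otherwise, $C$ depends there only on $n$ and the Ahlfors constant. We use the following notation.
\begin{itemize}
\item $B_Y=B(Y,\delta(Y)/2)$ and $T_Y=\pom\cap B(Y,2\delta(Y))$, so that $\sigma(T_Y)\approx\delta(Y)^{n-1}$.
\item $\gamma(x)=\{Y\in\om:x\in T_Y\}$ and $NF(x)=\sup_{\gamma(x)}|F|$.
\item $M$ is the Hardy--Littlewood maximal operator on $\pom$, and $M_sf=M(|f|^s)^{1/s}$.
\item $\omega^X$ is harmonic measure, $G$ is the Green function, and $G\mu=\int G(\cdot,Y)\,d\mu(Y)$.
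\item $\eta_\tau$ is a smooth cut-off with $\eta_\tau=0$ on $\{\delta\le\tau\}$, $\eta_\tau=1$ on $\{\delta\ge2\tau\}$, and $|\nabla^i\eta_\tau|\le C\tau^{-i}$ for $i=1,2$.
\end{itemize}
Functions that vanish on the boundary are extended by zero. Fubini's theorem gives
\begin{equation}\label{fub}
\int_\om F\,dY=\int_{\pom}\int_{\gamma(x)}\frac{F(Y)}{\sigma(T_Y)}\,dY\,d\sigma(x).
\end{equation}
If a measure $m$ on $\om$ satisfies $m(B(x,r))\le Ar^{n-1}$ for all $x\in\pom$ and $r>0$, then Carleson's inequality holds:
\begin{equation}\label{carl}
\int_\om|F|\,dm\le CA\int_{\pom}NF\,d\sigma.
\end{equation}
If $u$ is harmonic, $D>0$ is smooth, $\Phi$ is smooth and convex, and $\xi=u/D$, then
\begin{equation}\label{conv}
\Delta\big(D\Phi(\xi)\big)\ge-\big(\xi\Phi'(\xi)-\Phi(\xi)\big)\Delta D,
\end{equation}
because the difference of the two sides is $D\Phi''(\xi)|\nabla\xi|^2$.

\begin{definition}\label{def.Dp}
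We say that $(D)_p$ holds if $\|Nu_f\|_{L^p(\sigma)}\le C_p\|f\|_{L^p(\sigma)}$ for all $f\in C(\pom)$, where $u_f(X)=\int f\,d\omega^X$.
\end{definition}

By interpolation with the maximum principle, $(D)_p$ holds for every $p>p_\om$.

\subsection{Estimates for the Green function}
Ahlfors regularity implies Wiener regularity and the following standard estimate, for some $\alpha\in(0,1)$. If $u\ge0$ is subharmonic in $\om\cap B(x,r)$, $x\in\pom$, and vanishes continuously on $\pom\cap B(x,r)$, then
\begin{equation}\label{hold}
u(Y)\le C(|Y-x|/r)^\alpha\sup_{\om\cap B(x,r)}u\qquad\text{for }Y\in\om\cap B(x,r).
\end{equation}

\begin{lemma}\label{lem.G}
For $X,Y\in\om$ and $t>0$,
\begin{gather}
G\1_{\{\delta<t\}}(X)\le Ct^2\min\{1,\delta(X)/t\}^\alpha,\label{layer}\\
G(X,Y)\le C\delta(Y)^{2-n}\omega^X\big(B(Y,C\delta(Y))\big)\quad\text{if }|X-Y|\ge\delta(Y)/10.\label{cfms}
\end{gather}
\end{lemma}

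\begin{proof}
The maximum $m$ of $G\1_{\{\delta<t\}}$ is attained within distance $t$ of some $x\in\pom$. Comparison in $\om\cap B(x,Rt)$ and \eqref{hold} give $m\le R^2t^2+CR^{-\alpha}m$. Taking $R$ large, we get $m\le Ct^2$.

Hence the potential of $\{2^{-j-1}t\le\delta<2^{-j}t\}$ is at most $C4^{-j}t^2$. It is harmonic where $\delta<2^{-j-1}t$, so by \eqref{hold} it is also at most $C4^{-j}t^2(2^j\delta/t)^\alpha$. Summing over $j\ge0$ proves \eqref{layer}.

If $|X-Y|=\delta(Y)/10$, then $G(X,Y)\le C\delta(Y)^{2-n}$ by \eqref{layer} and the mean value property. For such $X$, the harmonic measure in \eqref{cfms} is at least $1/2$ by \eqref{hold}. The maximum principle gives \eqref{cfms}.
\end{proof}

\begin{lemma}\label{lem.Gt}
Let $\wt G(X,Y)=\fint_{B_Y}G(X,Z)\,dZ$. Then $\wt G(\cdot,Y)$ is superharmonic, $\wt G\le G$, $\wt G(X,Y)\approx\wt G(Y,X)$, and
\[\delta(X)|\nabla_X\wt G(X,Y)|\le C\wt G(X,Y)\le C'\delta(X)^{2-n}\omega^Y\big(B(X,C\delta(X))\big).\]
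\end{lemma}

\begin{proof}
The first two assertions follow from the superharmonicity of $G$. Suppose $|X-Y|\ge\frac23\max\{\delta(X),\delta(Y)\}$. Then $\wt G(X,Y)=G(X,Y)=\wt G(Y,X)$, and $\wt G(\cdot,Y)$ is harmonic in $B(X,\delta(X)/6)$. The claims follow from Harnack's inequality and \eqref{cfms}.

Otherwise $\delta(X)\approx\delta(Y)$. By \eqref{layer}, $\wt G(\cdot,Y)\le C\delta(Y)^{2-n}$ everywhere, and its Laplacian is bounded by $C\delta(Y)^{-n}$. Comparison with the Green function of a ball gives $\wt G(X,Y)\ge c\delta(Y)^{2-n}$. The harmonic measure in the statement is at least $1/2$. The claims follow from these facts and interior estimates.
\end{proof}

\subsection{Two facts about $(D)_p$}

\begin{lemma}\label{lem.point}
Suppose that $|u_f(X)|\le A\delta(X)^{-(n-1)/p}\|f\|_p$ for all $X\in\om$ and $f\in C(\pom)$. Then $p_\om\le p$. Consequently,
\[(D)_p\ \Longrightarrow\ P_p(\om)<\infty\ \Longrightarrow\ p_\om\le p.\]
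\end{lemma}

\begin{proof}
By duality, the hypothesis extends to bounded Borel data. Let $f\ge0$, $Y\in\gamma(x)$ and $r_j=2^{j+5}\delta(Y)$. Let $u_0$ be the extension of $f\1_{B(x,r_0)}$. For $j\ge1$ let $u_j$ be the extension of $f\1_{B(x,r_j)\setminus B(x,r_{j-1})}$. Then
\[u_j\le CA(r_j/\delta)^{(n-1)/p}M_pf(x).\]
For $j\ge1$, $u_j$ extended by zero is subharmonic in $B(x,r_{j-1})$. Ahlfors regularity gives $\fint_{B(x,r)}(r/\delta)^\beta\le C_\beta$ for $0<\beta<1$. Therefore
\[\sup_{B(x,r_{j-1}/2)}u_j\le C\Big(\fint_{B(x,r_{j-1})}u_j^{1/n}\Big)^n\le CA\,M_pf(x).\]
By \eqref{hold}, $u_j(Y)\le CA2^{-j\alpha}M_pf(x)$. Thus $Nu_f\le CA\,M_pf$, which gives $(D)_r$ for all $r>p$.

The first implication in the display follows from \eqref{fub}. If $P_p(\om)<\infty$, the mean value property gives the pointwise bound when $\delta(X)$ is small, and the maximum principle gives it for the remaining $X$.
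\end{proof}

The next lemma uses two published results.
\begin{enumerate}[(a)]
\item If $p_\om<\infty$, then $\pom$ is uniformly rectifiable (see the main theorem of \cite{AHMMT}).
\item Say that $F$ satisfies the Carleson estimate in an open set $O$ if $F^2\dist(\cdot,\partial O)\,dX$ is a Carleson measure in $O$. Let $E$ be uniformly rectifiable. Suppose $F$ satisfies this estimate in each bounded chord-arc subdomain of $\R^n\setminus E$, with a bound controlled by the chord-arc constants. Then it satisfies the estimate in $\R^n\setminus E$, with a controlled bound \cite{HMM}.
\end{enumerate}

\begin{lemma}\label{lem.pot}
If $p_\om<\infty$, there is $C_\om$ such that every measure $\vartheta\ge0$ with $G\vartheta\le1$ satisfies $\int_{B(x,r)}\delta\,d\vartheta\le C_\om r^{n-1}$ for $x\in\pom$ and $r>0$.
\end{lemma}

\begin{proof}
Put $F^2=\int|B_Y|^{-1}\1_{B_Y}\,d\vartheta(Y)$. Then $G(F^2)=\wt G\vartheta\le1$, and it suffices to prove the Carleson estimate for $F$. By (a) and (b), we may work in a bounded chord-arc subdomain $O\subset\om$, where $G_O(F^2)\le1$. For the rest of the proof all notation refers to $O$.

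Let $B$ be a ball of radius $r$ centered on $\partial O$, with corkscrew point $X_B$. For $Y\in3B\cap O$ we have $G(X_B,Y)\ge c\delta(Y)^{2-n}\omega^{X_B}(T_Y)$ by \cite{JK}. Hence the function
\[A_r(y)=\int_{\gamma(y)\cap B(y,r)}F^2\delta^{2-n}\]
satisfies $\int_BA_r\,d\omega^{X_B}\le C$. Since $\omega^{X_B}\in A_\infty(\sigma)$ by \cite{DJ}, we get $A_r\le C'$ on a subset of $B$ of measure at least $\sigma(B)/2$. Also $\int_{B_Y}F^2\le C\delta(Y)^{n-2}$ for every $Y$, because $G(F^2)(Y)\le1$. The John--Nirenberg lemma for Carleson measures now gives the estimate in $O$.
\end{proof}

\section{Barriers}

\subsection{From barriers to solvability}
Define
\[K(\om):=\sup\big\{\|G(a\delta^{-2})\|_\infty:\ a\ge0,\ \|a\|_{\mathcal C}\le1\big\}.\]

\begin{proposition}\label{prop.K}
There is $\epsilon_*>0$, depending only on $n$ and the Ahlfors constant, such that $\kappa(\om)<\epsilon_*$ implies $K(\om)<\infty$. If $\om$ is chord-arc, then $K(\om)$ is bounded in terms of $n$ and the chord-arc constants, whatever the value of $\kappa(\om)$.
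\end{proposition}

\begin{proof}
Fix $X\in\om$ and rescale so that $\delta(X)=1$. Let $g$ and $\omega'$ be the Green function and the harmonic measure of $\om\cap B(X,R)$ with pole $X$. By \eqref{hold} we can fix $R\le C$ so that $\omega'(\partial B(X,R))\le1/2$. For $0<\tau<1/10$, let
\[n_\tau:=\int_{\pom}N\big(\1_{\{\delta>\tau\}\setminus B_X}\,g/\delta\big)\,d\sigma<\infty.\]

{\bf Step 1: It suffices to bound $n_\tau$ uniformly in $X$ and $\tau$.} Let $\|a\|_{\mathcal C}\le1$, with $a$ compactly supported in $\om$, and let $v=G(a\delta^{-2})$. By the maximum principle and \eqref{carl},
\[v(X)\le\int ga\delta^{-2}+\tfrac12\|v\|_\infty\le C+C\sup_\tau n_\tau+\tfrac12\|v\|_\infty.\]
We take the supremum in $X$ and absorb the last term. Monotone convergence removes the assumption on the support.

{\bf Step 2: A maximal estimate.} Put $k_\tau(x)=\tau^{1-n}\omega'(B(x,\tau))$ for $x\in\pom$. Let $Y\in\gamma(x)\setminus B_X$ with $\delta(Y)>\tau$. If $B(Y,C\delta(Y))\subset B(X,R)$, the proof of \eqref{cfms} applies to $g$ and gives
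\[g(Y)/\delta(Y)\le C\delta(Y)^{1-n}\omega'\big(\pom\cap B(Y,C\delta(Y))\big)\le CMk_\tau(x).\]
Otherwise $g(Y)\le C\delta(Y)$, by comparison with the Green function of $B(X,R)$. The integrand in $n_\tau$ vanishes outside $B(X,CR)$. The $L\log L$ maximal inequality therefore yields
\begin{equation}\label{llogl}
n_\tau\le C+C\int k_\tau\log^+k_\tau\,d\sigma.
\end{equation}
On $\pom$ we have $\omega'\le\omega^X$. In a chord-arc domain, the reverse H\"older inequality of \cite{DJ} thus bounds the right side of \eqref{llogl}. This proves the second assertion.

{\bf Step 3: An entropy estimate.} Let $D$ be an $\epsilon$-barrier, $\epsilon\le1$, and let $V=a\delta^{-2}$ be its potential. We write $C_D$ for constants that also depend on $\sup(D/\delta)/\inf(D/\delta)$. Multiplying $D$ by a constant, we arrange that $D\le C_D\delta$ and that $D>g$ near $\partial B_X$. Set
\[Z=g\log^+(g/D)\ \text{ in }\om\setminus B_X,\qquad Z=0\ \text{ in }B_X.\]
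Then $Z$ is continuous, vanishes on $\pom$, and vanishes near every point of $\om$ where $g$ is not harmonic.

The function $\Phi(\xi)=\xi\log^+\xi$ is convex and satisfies $0\le\xi\Phi'-\Phi\le\xi$. Applying \eqref{conv} to mollifications of $D$ and $\Phi$, we get $\Delta Z\ge-gV\1_{\om\setminus B_X}$. Hence $Z\le G(gV\1_{\om\setminus B_X})$. By Fubini's theorem and \eqref{layer},
\[\tau^{-2}\int_{\{\delta<2\tau\}}Z\le C\int_{\om\setminus B_X}\min\{1,\delta/\tau\}^\alpha\,gV.\]
The region $\{\delta>\tau\}$ contributes at most $C\epsilon n_\tau$, by \eqref{carl}. By \eqref{cfms} and Fubini's theorem, $\int_{\{\delta<t\}}g\le Ct^2$ for $t\le1/5$. So the region where $\delta\approx2^{-j}\tau$, $j\ge0$, contributes at most $C\epsilon2^{-j\alpha}$. We conclude that
\begin{equation}\label{ent}
\tau^{-2}\int_{\{\delta<2\tau\}}Z\le C\epsilon(1+n_\tau).
\end{equation}

{\bf Step 4: Absorption.} Away from $X$ we have $\Delta g=\omega'$. Testing with a cut-off gives $k_\tau(x)\le C\fint_{B(x,2\tau)}g/\tau$. We use Jensen's inequality, and then the bound $D\le C_D\tau$ on $\{\delta<2\tau\}$:
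\[\int k_\tau\log^+k_\tau\,d\sigma\le\frac C{\tau^2}\int_{\{\delta<2\tau\}}g\log^+\frac{Cg}\tau\le\frac C{\tau^2}\int_{\{\delta<2\tau\}}(Z+C_Dg).\]
With \eqref{llogl} and \eqref{ent}, this gives $n_\tau\le C_D+C\epsilon n_\tau$, where $C$ does not depend on $D$. So $n_\tau\le2C_D$ if $\epsilon\le\epsilon_*:=1/(2C)$.
\end{proof}

\begin{proposition}\label{prop.suff}
If $K(\om)<\infty$, then $p_\om\le1+K(\om)\kappa(\om)$.
\end{proposition}

\begin{proof}
Let $p>1+K(\om)\kappa(\om)$. Choose a barrier $D$ whose potential $V=a\delta^{-2}$ satisfies $\|GV\|_\infty<p-1$. The equation $h=1+(p-1)^{-1}G(Vh)$ has a bounded solution $h\ge1$, given by a Neumann series. It satisfies $-(p-1)\Delta h=Vh$. Hence $h\in W^{2,r}_{\rm loc}$ for all $r<\infty$, and $\delta|\nabla h|$ is bounded. In this proof, constants may depend on $D$, $h$ and $p$.

Let $f>0$ be continuous, $u=u_f$, and $W=u^ph^{1-p}$. By \eqref{conv} with $\Phi(\xi)=\xi^p$, and by Harnack's inequality,
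\[\Delta W\ge VW,\qquad W+\delta|\nabla W|\le Cu^p.\]
Fix $X$. By \eqref{cfms}, there is $A=C\delta(X)^{1-n}$ such that $AD>G(X,\cdot)$ near $\partial B_X$. Define $g=G(X,\cdot)$ in $B_X$, and $g=\min\{G(X,\cdot),AD\}$ elsewhere. A minimum of two supersolutions of $\Delta-V$ is a supersolution. So $Vg-\Delta g$ is a measure that dominates the unit mass at $X$.

We test this inequality with $W\eta_\tau$, for small $\tau$:
\begin{align*}
W(X)&\le\int g\,\big(VW\eta_\tau-\Delta(W\eta_\tau)\big)\\
&\le\int g\,|2\nabla W\cdot\nabla\eta_\tau+W\Delta\eta_\tau|\le\frac{CA}\tau\int_{\{\delta<2\tau\}}u^p.
\end{align*}
Let $\tau\to0$, using \eqref{fub} and $u\in C(\overline\om)$. We find $u(X)^p\le C\delta(X)^{1-n}\|f\|_p^p$, and Lemma~\ref{lem.point} applies.
\end{proof}

\subsection{Construction of barriers}
In the next lemma it is essential that the constant in the gradient bound does not depend on the constant in $(D)_p$.

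\begin{lemma}\label{lem.maj}
Assume $(D)_p$ and let $q=p/(p-1)$. There is $A=A(\om,p)$ with the following property. For each continuous $F>0$ on $\om$ with $NF\in L^q(\sigma)$, there is a superharmonic function $S$ such that
\[S(X)\ge\delta(X)\inf_{B_X}F,\qquad\delta|\nabla S|\le CS,\qquad\|N(S/\delta)\|_q\le A\|NF\|_q.\]
\end{lemma}

\begin{proof}
We first treat a nonzero $F\ge0$ in $C_c(\om)$, using classical facts on reduced functions (see \cite{AG}). The least nonnegative superharmonic majorant of $\delta F$ is a bounded continuous potential $G\mu$. The measure $\mu$ is carried by the compact contact set $E=\{G\mu=\delta F\}$.

Let $f>0$ be continuous and $u=u_f$. The balayage of $u$ onto $E$ is a potential $G\vartheta\le u$, with $\vartheta$ carried by $E$. It equals $u$ on $E$ outside a polar set, which $\mu$ does not charge. Hence
\[\int u\,d\mu=\int G\vartheta\,d\mu=\int G\mu\,d\vartheta=\int\delta F\,d\vartheta.\]
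Let $\vartheta_j$ be the restriction of $\vartheta$ to $\{2^j<u\le2^{j+1}\}$, $j\in\mathbb Z$. Then $G\vartheta_j\le2^{j+1}$ on $\supp\vartheta_j$. By the Maria--Frostman maximum principle, the same bound holds everywhere. Lemma~\ref{lem.pot} and \eqref{carl} give
\[\int u\,d\mu\le C_\om\sum_j2^j\int_{\{Nu>2^j\}}NF\,d\sigma\le2C_\om\int Nu\,NF\,d\sigma\le A\|f\|_p\|NF\|_q.\]
By duality, the measure $\int\omega^Y\,d\mu(Y)$ has a density $\beta$ with $\|\beta\|_q\le A\|NF\|_q$.

By Lemma~\ref{lem.Gt}, the function $\wt G\mu$ is superharmonic and satisfies the gradient bound. The same lemma gives
\[N(\wt G\mu/\delta)\le CM\beta,\qquad\wt G\mu(X)\ge c\fint_{B_X}G\mu\ge c'\delta(X)\inf_{B_X}F.\]
So $S=\wt G\mu/c'$ works, with a larger $A$.

For general $F$, take $F_m\in C_c(\om)$ increasing to $F$. The corresponding $S_m$ are locally uniformly bounded and Lipschitz. A subsequence converges locally uniformly, and the limit has the three properties by Fatou's lemma.
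\end{proof}

\begin{proposition}\label{prop.nec}
If $(D)_p$ holds, then $\kappa(\om)\le C(p-1)/p$.
\end{proposition}

\begin{proof}
Let $q=p/(p-1)$ and $1<s<q$. It suffices to construct a $(C/s)$-barrier.

{\bf Step 1: A superharmonic function with a prescribed profile.} For $w\ge0$ in $L^q(\sigma)$, put
\[\mathcal Ew(X)=\sup_{r>\delta(X)}\Big(r^{1-n}\int_{B(X,r)}w^s\,d\sigma\Big)^{1/s}.\]
The operator $\mathcal E$ is sublinear. The function $\mathcal Ew$ is continuous, it is comparable to $\mathcal Ew(X)$ on $B_X$, and $N(\mathcal Ew)\le CM_sw$. Moreover,
\begin{equation}\label{EM}
\mathcal Ew(X)\approx\essinf_{\pom\cap B(X,4\delta(X))}M_sw.
\end{equation}
The bound $\lesssim$ is immediate. For the other one, split $w$ along $B(X,20\delta(X))$ and apply the weak type $(1,1)$ inequality to the inner part.

Start from $w_0=1$. Given $w_i$, Lemma~\ref{lem.maj} provides a superharmonic $S_i\ge\delta\,\mathcal Ew_i$ with $\delta|\nabla S_i|\le CS_i$, such that $w_{i+1}:=N(S_i/\delta)$ satisfies $\|w_{i+1}\|_q\le A\|w_i\|_q$. Here $A=A(\om,p,s)$. Define
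\[w=\sum_{i\ge0}(2A)^{-i}w_i\in L^q(\sigma),\qquad S=\sum_{i\ge0}(2A)^{-i}S_i.\]
Then $S\ge\delta\,\mathcal Ew$ and $N(S/\delta)\le2Aw$. The last inequality gives
\[S(X)/\delta(X)\le2A\essinf_{T_X}w\le CA\,\mathcal Ew(X).\]
So $S$ is superharmonic, comparable to $\delta\,\mathcal Ew$, and satisfies $\delta|\nabla S|\le CS$.

{\bf Step 2: The oscillation of the profile.} Let $\ell=\log M_sw$ and $m(x,r)=\essinf_{\pom\cap B(x,r)}\ell$. The Coifman--Rochberg theorem \cite{CR}, which holds in spaces of homogeneous type, says that $M(w^s)^{1/2}$ is an $A_1$ weight with constant independent of $w$. By Jensen's inequality,
\begin{equation}\label{blo}
\fint_{\pom\cap B(x,r)}\big(\ell-m(x,r)\big)\,d\sigma\le C/s\qquad\text{for }x\in\pom,\ r>0.
\end{equation}
Define
\[a(X)=\fint_{T_X}\big[m(x,\delta(X)/2)-m(x,8\delta(X))\big]\,d\sigma(x).\]
By \eqref{blo}, $0\le a\le C/s$. For almost every $x$ we have $m(x,\rho)\le\ell(x)$ for all $\rho$. Fubini's theorem and a telescoping sum then give
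\begin{align*}
\int_{B(x_0,r)\cap\om}a\,\frac{dX}\delta&\le C\int_{B(x_0,3r)}\sum_{j\ge0}\big[m(x,2^{-j-2}r)-m(x,2^{3-j}r)\big]\,d\sigma(x)\\
&\le5C\int_{B(x_0,3r)}\big(\ell-m(x_0,11r)\big)\,d\sigma\le C'r^{n-1}/s.
\end{align*}
Thus $\|a\|_{\mathcal C}\le C/s$.

{\bf Step 3: Dividing by the profile.} Let $\psi_0(Y)=\essinf_{\pom\cap B(Y,4\delta(Y))}\ell$. If $|Y-X|<\delta(X)/4$ and $x\in T_X$, then
\[B(x,\delta(X)/2)\subset B(Y,4\delta(Y))\subset B(x,8\delta(X)).\]
So $\psi_0$ oscillates by at most $a(X)$ on $B(X,\delta(X)/4)$. Smoothing $\psi_0$ with a sufficiently fine Whitney partition of unity gives a smooth $\psi$ with
\[|\psi-\psi_0|+\delta|\nabla\psi|+\delta^2|\nabla^2\psi|\le Ca.\]
Put $D=Se^{-\psi}$. By \eqref{EM} and Step 1, $D$ is comparable to $\delta$. Finally,
\[\Delta D=e^{-\psi}\big(\Delta S-2\nabla S\cdot\nabla\psi+S|\nabla\psi|^2-S\Delta\psi\big)\le Ca\,\delta^{-2}D.\]
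The constant $A$ affects only the bounds on $D/\delta$. Hence $D$ is a $(C/s)$-barrier.
\end{proof}

\section{Mean convexity and the Poisson kernel}

From now on, constants may depend on the chord-arc constants.

\subsection{Set-up in chord-arc domains}\label{S.setup}
We use the following standard facts \cite{JK,DJ,KT03}. Write $\nu$ for the \emph{inner} unit normal, so that $\nabla\1_\om=\nu\sigma$. Put $\HH_e=\{X\cdot e>0\}$ and $\HH=\HH_{e_n}$.
\begin{itemize}
\item The Carleson estimate and the boundary Harnack principle hold. If $h>0$ is harmonic near a boundary point and vanishes on $\pom$ there, then locally $\Delta h=k_h\sigma$, $k_h$ is an $A_\infty$ weight, and $h(Y)/\delta(Y)\approx\fint_{T_Y}k_h$.
\item We write $\om_j\to\om_\infty$ if the signed distance functions converge locally uniformly. A \emph{blow-up sequence} of $\om$ is $\om_j=(\om-x_j)/r_j$, with $x_j\in\pom$ and $r_j\to0$. Every such sequence has a subsequence converging to a chord-arc domain with unbounded boundary, called a \emph{blow-up}. Then $\nu_j\sigma_j\to\nu_\infty\sigma_\infty$ weakly, and every weak limit of $\sigma_j$ is comparable to $\sigma_\infty$.
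\item For $\sigma$-a.e.\ $x$, $(\om-x)/r\to\HH_{\nu(x)}$ as $r\to0$, with weak convergence of the surface measures. We call such points \emph{flat}.
\end{itemize}
A blow-up with constant normal $e$ is $\HH_e$. By compactness, (M1) and (M2) are respectively equivalent to the following statements.
\begin{itemize}
\item[(M1$'$)] Every blow-up is mean convex.
\item[(M2$'$)] If a blow-up sequence converges to $\HH_e$, then $\int_{B(0,R)}|\nu_j-e|\,d\sigma_j\to0$ for all $R$.
\end{itemize}
For the second equivalence, note that in this situation
\begin{equation}\label{excess}
\frac12\int_{B(0,R)}|\nu_j-e|^2\,d\sigma_j=\sigma_j(B(0,R))-c_nR^{n-1}+o(1).
\end{equation}

Suppose that $\om_j\to\HH_e$ with uniform chord-arc constants. Let $h_j>0$ be harmonic in $\om_j\cap B(0,R_j)$, $R_j\to\infty$, and vanish on $\pom_j$. Then
\begin{equation}\label{lin}
h_j/h_j(e)\to(X\cdot e)^+\quad\text{locally uniformly in }\R^n.
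\end{equation}
Indeed, the Carleson estimate and \eqref{hold} give compactness, and a positive harmonic function that vanishes on the boundary of a half-space is linear.

The convergence \eqref{lin} passes to gradients inside $\HH_e$, and to Laplacians as measures. Apply this at flat Lebesgue points of $k_h$, for $h$ as above. We obtain
\begin{equation}\label{nt}
h/\delta\to k_h\quad\text{and}\quad\nabla h\to k_h\nu\qquad\text{non-tangentially, $\sigma$-a.e.}
\end{equation}

\begin{lemma}\label{lem.shell}
Let $F$ have bounded support, $NF\in L^1(\sigma)$, and non-tangential limit $f$ a.e. Let $\chi$ be bounded, piecewise continuous, and supported in $[0,2]$. Then
\[\lim_{s\to0}\frac1s\int_\om\chi(\delta/s)F=\Big(\int_0^2\chi\Big)\int_{\pom}f\,d\sigma.\]
If such an $F$ is a locally Lipschitz vector field with $\diver F\in L^1(\om)$, then $\int_\om\diver F=-\int f\cdot\nu\,d\sigma$.
\end{lemma}

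\begin{proof}
Apply \eqref{fub}. The inner integral is at most $C\,NF(x)$. At a.e.\ flat point, rescaling by $s$ and dominated convergence show that it tends to $f(x)$ times the corresponding integral for $F=1$ in a half-space. That integral is $\int\chi$, by \eqref{fub} and translation invariance.

For the last assertion, test $\diver F$ against $\min\{1,\delta/s\}$. Then use that $\nabla\delta\to\nu$ non-tangentially at flat points.
\end{proof}

We study $b_t$ through the potential
\[v_t:=t^{-1}G\1_{\Sigma_t},\qquad\Delta v_t=b_t\sigma-t^{-1}\1_{\Sigma_t}\ \text{ in }\R^n.\]
By \eqref{layer}, $v_t\le Ct\min\{1,\delta/t\}^\alpha$. Lemma~\ref{lem.G} remains true in blow-ups, by exhaustion. There, \eqref{hold} gives the maximum principle for bounded subharmonic functions. Consequently, if $\om_j\to\om_\infty$, then for fixed $t$ the potentials $v_t$ converge locally uniformly and the measures $b_t\sigma$ converge weakly.

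Let $\Psi(0)=0$ and $\Psi'(r)=\min\{1,(2-r)^+\}$, so that $\Psi(\infty)=3/2$. In a half-space, $v_t=t\Psi(\delta/t)$. In a mean convex domain, $\Delta[t\Psi(\delta/t)]\le-t^{-1}\1_{\Sigma_t}$, and therefore
\begin{equation}\label{vle}
v_t\le t\Psi(\delta/t)\le\delta.
\end{equation}

Finally, let $\om$ be bounded and let $k$ be the Poisson kernel with a fixed pole. For small $t$, Harnack chains show that $v_t\approx t$ where $\delta\approx t$. The boundary Harnack principle then gives
\begin{equation}\label{bk}
b_t\approx k\Big/\fint_{\pom\cap B(x,t)}k\,d\sigma\qquad\text{a.e.\ on }\pom\cap B(x,t),\text{ for }x\in\pom.
\end{equation}

\subsection{The Poisson kernel near a flat piece}

\begin{lemma}\label{lem.flat}
Let $\om_j\to\HH$ be a blow-up sequence with $\int_{B(0,R)}|\nu_j-e_n|\,d\sigma_j\to0$ for all $R$. Let $h_j$ be as in \eqref{lin}, with $h_j(e_n)=1$. Then, for each $\eta>0$,
\[\sigma_j\big(\{|k_{h_j}-1|>\eta\}\cap B(0,1)\big)\to0.\]
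\end{lemma}

\begin{proof}
Choose $\Lambda_j\to\infty$ and $\epsilon_j\to0$ with $\int_{B(0,\Lambda_j+1)}|\nu_j-e_n|\,d\sigma_j<\epsilon_j^2$. Let $E_j$ be the set of $x\in\pom_j\cap B(0,1)$ such that
\[\int_{B(x,\rho)}|\nu_j-e_n|\,d\sigma_j\le\epsilon_j\rho^{n-1}\quad\text{for all }\rho\le\Lambda_j.\]
The maximal inequality gives $\sigma_j(B(0,1)\setminus E_j)\le C\epsilon_j$. Writing $Y=(Y',Y_n)$, put
\[O_j=\bigcup_{x\in E_j}\{Y:\ |Y'-x'|<Y_n-x_n,\ Y_n<4\}.\]
For large $j$, $O_j$ is bounded and star-shaped with respect to $B(3e_n,1/2)$. So it is a Lipschitz domain with uniform constants.

If $x_j\in E_j$ and $0<\rho_j\le10$, every limit of $(\om_j-x_j)/\rho_j$ has normal $e_n$, and so equals $\HH$. By \eqref{lin}, it follows that for large $j$
\[O_j\subset\om_j,\qquad E_j\subset\partial O_j,\qquad|\nabla'h_j|\le\theta_j\,\partial_nh_j\ \text{ in }O_j,\]
with $\theta_j\to0$. Here $\nabla'$ is the gradient in $Y'$.

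Let $w=\partial_nh_j$. Harmonicity gives $(\partial_n^2h_j)^2\le(n-1)\sum_{i<n}(\partial_i^2h_j)^2$. Hence $w^2-(n-1)|\nabla'h_j|^2$ is superharmonic. It is at least $(1-n\theta_j^2)w^2$ in $O_j$. Let $\varpi_j$ be the harmonic measure of $O_j$ with pole $3e_n$. The boundary values of $w$ then satisfy
\[\int w\,d\varpi_j=w(3e_n),\qquad\int w^2\,d\varpi_j\le\frac{w(3e_n)^2}{1-n\theta_j^2}.\]
Since $w(3e_n)\to1$, we get $\int(w-1)^2\,d\varpi_j\to0$. By Dahlberg's theorem \cite{Dah}, $w\to1$ in surface measure on $\partial O_j$. By \eqref{nt}, $w=k_{h_j}\,\nu_j\cdot e_n$ a.e.\ on $E_j$. This proves the lemma.
\end{proof}

\subsection{Recovering mean convexity}

\begin{proposition}\label{prop.rigid}
Let $\om$ be a chord-arc domain with unbounded boundary. If $b_s\le1$ a.e.\ for every $s>0$, then $\om$ is mean convex.
\end{proposition}

\begin{proof}
Let $U$ be the solution of $\Delta U=U$ in $\om$ with $U=1$ on $\pom$ and $0<U\le1$. Put $h=1-U$ and $w=|\nabla U|$. Our goal is the inequality $w\le U$.

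{\bf Step 0: First properties of $U$.} Near the boundary, $v_s(Y)/\delta(Y)\approx\fint_{T_Y}b_s\le1$. So $v_s\le C\min\{\delta,s\}$ in $\om$. Let $\Theta(r)=\fint_{\mathbb S^{n-1}}e^{r\theta_1}\,d\theta$. The mean value formula for $\Delta-1$ gives
\begin{equation}\label{Udecay}
U\le1/\Theta(\delta).
\end{equation}
Since $-\Delta h=U$, the maximum principle yields
\[h\le\sum_{j\in\mathbb Z}2^j\Theta(2^j)^{-1}v_{2^j}\le C\delta.\]
By interior estimates, $w\le C$ and $|\nabla w|\le C(1+1/\delta)$.

It also follows that $\Delta h=k\sigma-U\1_\om$ in $\R^n$, for some bounded $k\ge0$. At a flat Lebesgue point $x$ of $k$, every limit of $h(x+r\,\cdot)/r$ is Lipschitz, harmonic in $\HH_{\nu(x)}$ and zero outside. Its Laplacian identifies it as $k(x)(X\cdot\nu(x))^+$. Hence $\nabla h\to k\nu$ and $w\to k$ non-tangentially a.e.

Where $w>0$ we have $w\Delta w=w^2+|\nabla^2U|^2-|\nabla w|^2$. Choose coordinates in which $\nabla U$ is parallel to $e_n$ at the given point. As in \cite{SW},
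\[|\nabla^2U|^2-|\nabla w|^2\ge\sum_{i<n}U_{in}^2+\frac{(U-U_{nn})^2}{n-1}\ge\max\Big\{0,\frac{|\nabla w|^2}{2(n-1)}-1\Big\}.\]
Thus $w$ is subharmonic in $\om$. Since it is bounded, we have, as measures,
\begin{equation}\label{kato}
\Delta w\ge w\qquad\text{and}\qquad\Delta w\ge c|\nabla w|^2-C.
\end{equation}

{\bf Step 1: Testing the hypothesis.} Let $0\le\phi\in C_c^\infty(\R^n)$. We claim that
\begin{equation}\label{green}
\int_\om v_s\,\Delta(\phi w)\le\int\phi kb_s\,d\sigma-\frac1s\int_{\Sigma_s}\phi w.
\end{equation}
For $\tau<s/4$ we have $\Delta(v_s\eta_\tau)=m_\tau-s^{-1}\1_{\Sigma_s}$, where $|m_\tau|\le C\tau^{-1}\1_{\Sigma_\tau}$. Moreover $m_\tau\to b_s\sigma$ weakly as $\tau\to0$. For $f\in C_c(\R^n)$, Lemma~\ref{lem.shell} gives
\[\limsup_{\tau\to0}\int|\phi w-f||m_\tau|\le C\int|\phi k-f|\,d\sigma.\]
The right side can be made arbitrarily small. So $\int\phi w\,m_\tau\to\int\phi kb_s\,d\sigma$.

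Now let $\tau\to0$ in the identity $\int v_s\eta_\tau\,\Delta(\phi w)=\int\phi w\,\Delta(v_s\eta_\tau)$. On the left, use Fatou's lemma for the term $\phi\Delta w\ge0$ and dominated convergence for the other terms. This proves \eqref{green}.

Next, $w\ge\nabla h\cdot\nabla\delta$, and $s^{-1}\1_{\Sigma_s}\nabla\delta$ is the gradient of $1-\Psi'(\delta/s)$. Also $\int_\om\diver(\phi\nabla h)=-\int\phi k\,d\sigma$. An integration by parts therefore gives
\[\frac1s\int_{\Sigma_s}\phi w\ge\int\phi k\,d\sigma+\int_\om\Psi'(\delta/s)\,(\nabla\phi\cdot\nabla h-\phi U).\]
We insert this in \eqref{green}, use $b_s\le1$, and divide by $s$:
\begin{equation}\label{key}
\int_\om\frac{v_s}s\,\Delta(\phi w)\le\frac1s\int_\om\Psi'(\delta/s)(\phi U-\nabla\phi\cdot\nabla h).
\end{equation}

{\bf Step 2: The limit $s\to0$.} By Lemma~\ref{lem.shell}, the right side of \eqref{key} tends to $\frac32\int(\phi-k\,\partial_\nu\phi)\,d\sigma$.

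We also have $v_s/s\to3/2$, pointwise and boundedly. Indeed, with $\chi(r)=r\1_{(1,2)}(r)$,
\[\frac{v_s(X)}s=\frac1s\int_\om\chi(\delta/s)\,\frac{G(X,\cdot)}\delta.\]
By \eqref{cfms}, for small $s$ the part outside $B(X,R)$ is at most $C\omega^X(\R^n\setminus B(X,R/2))$, which is small for large $R$. To the rest we apply Lemma~\ref{lem.shell} and \eqref{nt}, after cutting off the pole. The maximal function is integrable because $k^X$ is locally in $L^{q}$ for some $q>1$. The limit is $\frac32\int k^X\,d\sigma=\frac32$.

Take first $\phi=\zeta^2$. By \eqref{kato}, $\Delta(\zeta^2w)\ge\frac c2\zeta^2|\nabla w|^2-C_\zeta\1_{\supp\zeta}$. So \eqref{key} and Fatou's lemma show that $\nabla w$ is square integrable on bounded subsets of $\om$.

For general $\phi$ we may now use $\Delta w\ge w$ and pass to the limit in \eqref{key}:
\[\int_\om\big(\phi w+\nabla\phi\cdot\nabla w+\diver(w\nabla\phi)\big)\le\int(\phi-k\,\partial_\nu\phi)\,d\sigma.\]
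By Lemma~\ref{lem.shell}, the divergence term cancels the last term on the right. We subtract the identity $\int_\om(\phi U+\nabla\phi\cdot\nabla U)=\int\phi k\,d\sigma$. For $z=w-U$, this gives
\begin{equation}\label{robin}
\int_\om(\phi z+\nabla\phi\cdot\nabla z)+\int_{\pom}(k-1)\phi\,d\sigma\le0.
\end{equation}

{\bf Step 3: $w\le U$.} The non-tangential limit of $z$ is $k-1$. We claim that \eqref{robin} holds for $\phi=\zeta^2z^+$, $\zeta\in C_c^\infty(\R^n)$, with boundary values $\zeta^2(k-1)^+$.

By Jones' extension theorem \cite{Jones} and truncation, this $\phi$ has a bounded, nonnegative, compactly supported extension in $W^{1,2}(\R^n)$. Its mollifications converge in $W^{1,2}$. They also converge at every Lebesgue point, hence $\mathcal H^{n-1}$-a.e. By the corkscrew condition, their limit on $\pom$ agrees a.e.\ with the non-tangential limit. This proves the claim.

For this $\phi$ the boundary term in \eqref{robin} is nonnegative. Young's inequality then gives
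\[\int_\om\zeta^2(z^+)^2\le\int_\om|\nabla\zeta|^2(z^+)^2.\]
Since $z$ is bounded, we may let $\zeta$ approach $e^{-|X|/2}$, for which $|\nabla\zeta|^2=\zeta^2/4$. So $z^+=0$.

{\bf Step 4: Conclusion.} The hypothesis is invariant under dilations. Hence the solution $U_\lambda$ of $\Delta U_\lambda=\lambda^2U_\lambda$ with boundary value $1$ satisfies $|\nabla U_\lambda|\le\lambda U_\lambda$. For $d_\lambda=-\lambda^{-1}\log U_\lambda$ this means
\[|\nabla d_\lambda|\le1,\qquad\Delta d_\lambda=\lambda(|\nabla d_\lambda|^2-1)\le0.\]
The gradient bound and \eqref{Udecay} give $\lambda^{-1}\log\Theta(\lambda\delta)\le d_\lambda\le\delta$. So $d_\lambda\to\delta$ locally uniformly as $\lambda\to\infty$, and $\delta$ is superharmonic.
\end{proof}

\section{Proofs of the main theorems and the corollary}

\subsection{Proof of Theorem \ref{ThA}}
If $p_\om=1$, then $\kappa(\om)=0$ by Proposition~\ref{prop.nec}. If $\kappa(\om)=0$, then $K(\om)<\infty$ by Proposition~\ref{prop.K}, and $p_\om=1$ by Proposition~\ref{prop.suff}.

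If $\om$ is chord-arc, then $p_\om<\infty$ by \cite{DJ}. The same three propositions give $\kappa(\om)\le C(p_\om-1)$ and $p_\om-1\le C\kappa(\om)$. \qed

\subsection{Proof of Theorem \ref{ThB}}
We pass to subsequences without comment. For a blow-up sequence $\om_j$, we write $v^j$ and $b^j$ for the functions $v_1$ and $b_1$ of $\om_j$.

\medskip
{\bf Step 1: (i) implies (iii).} Suppose (iii) fails. Then there are $\eta>0$ and a blow-up sequence $\om_j\to\om_\infty$ such that the restrictions $m_j$ of $\sigma_j$ to $\{b^j>1+\eta\}\cap B(0,1)$ converge weakly to a nonzero measure $m\le C\sigma_\infty$. By (M1$'$) and \eqref{vle}, $\lim v^j\le\delta_\infty$.

Choose a flat point $x$ of $\om_\infty$ at which $m$ has positive density, and rotate so that the normal there is $e_n$. Take $y_j\in\pom_j$ with $y_j\to x$. If $\rho_j\to0$ slowly enough, then
\[(\om_j-y_j)/\rho_j\to\HH,\qquad m_j(B(y_j,\rho_j))\ge c\rho_j^{n-1},\qquad\limsup_jh_j(e_n)\le1,\]
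where $h_j=v^j(y_j+\rho_j\,\cdot)/\rho_j$.

These domains form a blow-up sequence of $\om$, so (M2$'$) and Lemma~\ref{lem.flat} apply. They show that $k_{h_j}/h_j(e_n)\to1$ in measure on the unit ball. But $k_{h_j}=b^j(y_j+\rho_j\,\cdot)$ exceeds $1+\eta$ on a subset of measure at least $c$. This is a contradiction.

\medskip
{\bf Step 2: (iii) implies $(D)_p$ for all $p>1$.} We use a stopping time argument of John--Str\"omberg type \cite{Str}. Let $\omega=k\sigma$ be harmonic measure with a fixed pole. For a dyadic cube $Q$ of $\pom$, put $k_Q=\omega(Q)/\sigma(Q)$.

By \eqref{bk}, (iii) with $\eta=1$, and the $A_\infty$ property, there is a fixed $C_1\ge1$ with the following property. For every $\theta>0$, all sufficiently small cubes satisfy
\[\omega(Q\cap\{k>C_1k_Q\})\le\theta\,\omega(Q).\]
Consider the maximal cubes $Q'\subset Q$ with $k_{Q'}>2C_1k_Q$. For a fixed $C_2$, we have $k_{Q'}\le C_2k_Q$, and $k\le C_2k_Q$ a.e.\ outside their union. At least half of $\omega(Q')$ lies in $\{k>C_1k_Q\}$, so $\sum\omega(Q')\le2\theta\,\omega(Q)$. Iterating,
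\[\omega(Q\cap\{k>C_2^ik_Q\})\le(2\theta)^i\omega(Q)\qquad\text{for }i\ge1.\]
Given $q<\infty$, choose $\theta$ with $2\theta C_2^{q-1}\le1/2$. Then $\fint_Qk^q\,d\sigma\le Ck_Q^q$ for small cubes, and hence for all cubes with a larger constant. This reverse H\"older inequality gives $(D)_p$ for $p=q/(q-1)$.

\medskip
{\bf Step 3: (iii) implies (ii).} Taking $f$ constant and using Lemma~\ref{lem.shell}, we see that $P_p(\om)\ge1$. For the upper bound, let $E=\{b_t>1+\eta\}$. Split $u_f=u_1+u_2$, with data $f\1_{\pom\setminus E}$ and $f\1_E$. By Jensen's inequality,
\[\frac1t\int_{\Sigma_t}|u_1|^p\le\int_{\pom\setminus E}|f|^pb_t\,d\sigma\le(1+\eta)\|f\|_p^p.\]
Fix $1<r<p$. H\"older's inequality gives $|u_2(Y)|\le u_{|f|^r}(Y)^{1/r}\,\omega^Y(E)^{1-1/r}$. By $(D)_{p/r}$ and \eqref{fub},
\[\Big(\frac1t\int_{\Sigma_t}|u_2|^p\Big)^{1/p}\le C\|f\|_p\,\sup_{Y\in\Sigma_t}\omega^Y(E)^{1-1/r}.\]
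For $Y\in\Sigma_t$, \eqref{hold} and $(D)_2$ give
\[\omega^Y(E)\le CR^{-\alpha}+C\big(t^{1-n}\sigma(E\cap B(Y,Rt))\big)^{1/2}.\]
By (iii), the supremum above tends to $0$ with $t$. Thus $P_p(\om)\le(1+\eta)^{1/p}$ for every $\eta>0$.

\medskip
{\bf Step 4: (ii) implies (iii).} Suppose that along a blow-up sequence the sets $E_j=\{b^j>1+\eta\}\cap B(0,1)$ satisfy $\sigma_j(E_j)\to m>0$. Let $u_j$ be the harmonic measure of $E_j$, and let $\Sigma^j$ be the layer $\Sigma_1$ of $\om_j$. Then $\int_{\Sigma^j}u_j\ge(1+\eta)\sigma_j(E_j)$.

Let $X_j$ be a corkscrew point for the unit ball. For $Y\in\Sigma^j$ with $|Y|$ large,
\[u_j(Y)\le CG_j(Y,X_j)\le C\omega_j^{X_j}(B(Y,C)),\]
by \cite{JK} and \eqref{cfms}. With \eqref{hold}, this gives $\int_{\Sigma^j\setminus B(0,R)}u_j\le CR^{-\alpha}$ for large $R$.

The set $\Sigma^j\cap B(0,R)$ has volume at most $CR^{n-1}$. On it we use H\"older's inequality and (ii), and we let $j\to\infty$:
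\[(1+\eta)m\le(CR^{n-1})^{1-1/p}m^{1/p}+CR^{-\alpha}.\]
Letting $p\to1$ and then $R\to\infty$ gives a contradiction.

\medskip
{\bf Step 5: (iii) implies (M2).} Let $\om_j\to\HH$ be a blow-up sequence. In the slab $\{|X_n|<1/2\}$, $v^j\to X_n^+$ locally uniformly. Let $\phi\ge0$ be smooth and compactly supported in this slab. For large $j$, $v^j$ is harmonic in $\om_j$ near $\supp\phi$, and
\[2\int\phi|\nabla v^j|^2=\int(v^j)^2\Delta\phi.\]
So the gradients converge strongly in $L^2_{\rm loc}$ of the slab.

By Step 2 and \eqref{bk}, the $b^j$ are locally bounded in $L^3(\sigma_j)$. The same then holds for $N(\nabla v^j\,\1_{\supp\phi})$. The Rellich field
\[Z_j=2\,\partial_nv^j\,\nabla v^j-|\nabla v^j|^2e_n\]
is divergence free in $\om_j$ near $\supp\phi$. Lemma~\ref{lem.shell} and \eqref{nt} give
\[\int\phi\,(b^j)^2\,\nu_j\cdot e_n\,d\sigma_j=-\int_{\om_j}\nabla\phi\cdot Z_j\longrightarrow\int_{\partial\HH}\phi.\]
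Also $\int\phi\,b^j\,d\sigma_j\to\int_{\partial\HH}\phi$. Therefore
\[\int\phi\,(b^j)^2(1-\nu_j\cdot e_n)\,d\sigma_j\le\int\phi\,b^j(b^j-1)^+\,d\sigma_j+o(1).\]
The right side tends to $0$, by (iii) and the $L^3$ bound.

By \eqref{bk} and the $A_\infty$ property, $\sigma_j(\{b^j<\theta\}\cap\supp\phi)\to0$ as $\theta\to0$, uniformly in $j$. Hence $\int\phi\,(1-\nu_j\cdot e_n)\,d\sigma_j\to0$, which gives (M2$'$).

\medskip
{\bf Step 6: (iii) implies (M1).} Let $\om_j\to\om_\infty$ be any blow-up sequence, with $\sigma_j\to\mu\le C\sigma_\infty$. At a flat point of $\om_\infty$, rescale slowly as in Step 1. Then (M2$'$) and \eqref{excess} show that $d\mu/d\sigma_\infty\le1$ at almost every such point. So $\mu\le\sigma_\infty$.

Fix $s>0$, and let $b_s^j$ be the function $b_s$ of $\om_j$. By (iii) and the local $L^3$ bound, $(b_s^j-1)^+\sigma_j\to0$ locally in mass. Hence
\[b_s^\infty\sigma_\infty=\lim_jb_s^j\sigma_j\le\mu\le\sigma_\infty.\]
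By Proposition~\ref{prop.rigid}, $\om_\infty$ is mean convex. This is (M1$'$), and the proof is complete. \qed

\subsection{Proof of Corollary \ref{Cor}}
In case (1), \eqref{vle} and \eqref{nt} give $b_t\le1$, so (iii) of Theorem~\ref{ThB} holds.

In case (2), every blow-up sequence has a subsequence along which the normals converge locally in mean to a constant vector. So all blow-ups are half-spaces, and (M1$'$) and (M2$'$) hold.

In case (3), a blow-up sequence coincides in balls $B(0,R_j)$, $R_j\to\infty$, with sets $\Phi_j(K_j)$. Here the $K_j$ are uniformly Lipschitz convex domains, $\Phi_j(0)=0$, and $\|\nabla\Phi_j-I\|_\infty\to0$. Surface measures of convergent convex domains converge weakly. So every blow-up is convex and $\sigma_j\to\sigma_\infty$. This gives (M1$'$), and (M2$'$) follows from \eqref{excess}.

In case (4), along a subsequence the rescalings of $h$ converge to a linear function and those of $g$ to a convex function. In both cases the gradients converge in $L^1_{\rm loc}$. Again every blow-up is convex and $\sigma_j\to\sigma_\infty$. \qed

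\appendix
\section{Proof of Remarks \ref{rm.cone} and \ref{rm.M2}}\label{S.app}

\begin{proof}[Proof of Remark \ref{rm.cone}]
Put the vertex at $0$. Let $\varphi$ be the first Dirichlet eigenfunction of $O$, with eigenvalue $\beta(\beta+n-2)$, $\beta>0$. The function $|X|^\beta\varphi(X/|X|)$ is harmonic in the cone. By the boundary Harnack principle and Hopf's lemma, $k(x)\approx|x|^{\beta-1}$. This weight satisfies all reverse H\"older inequalities exactly when $\beta\ge1$.
\end{proof}

\begin{proof}[Proof of Remark \ref{rm.M2}]
By \cite{AAN}, there is a nonconstant inner function $I$ on the unit disk with
\[(1-|z|^2)|I'(z)|/(1-|I(z)|^2)\to0\qquad\text{as }|z|\to1.\]
Put $H=(1+I)/(1-I)$ and let $f'=H^{p-1}$. Then $|\arg f'|\le(p-1)\pi/2<\pi/2$, so $f$ maps the disk conformally onto a bounded Lipschitz domain. Since $\log f'$ is in the little Bloch space, the boundary is asymptotically conformal \cite[Chapter 11]{Pom}. Hence all blow-ups are half-planes.

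For the pole $f(0)$ and $q=p/(p-1)$,
\[\int k^q\,d\sigma=c\int_0^{2\pi}|f'|^{1-q}\,d\theta=c\int_0^{2\pi}|H|^{-1}\,d\theta.\]
The function $1/H$ has positive real part, and its boundary values are purely imaginary a.e. If they were integrable, Smirnov's theorem would put $1/H$ in the Hardy space $H^1$, and its real part would vanish. So $k\notin L^q$, and $(D)_p$ fails.
\end{proof}

\end{document}
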